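\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\epsilon}
\newcommand{\ve}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Anderson localization for all time]{Anderson localization for all time for the nonlinear random Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the one dimensional lattice equation
\begin{equation}\label{nls}
\ii\dot q_j=v_jq_j+\eps_1(q_{j-1}+q_{j+1})+\eps_2|q_j|^2q_j,\qquad j\in\Z .
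\end{equation}
The entries of $V=\{v_j\}$ are independent and uniformly distributed on $[0,1]$, the hopping $\eps_1>0$ is arbitrary, and $\eps_2\in\R$ is small. The flow is global on $\ell^2$ and conserves the norm. For $\eps_2=0$ it is generated by
\[
(Hq)_j=v_jq_j+\eps_1(q_{j-1}+q_{j+1}),
\]
which almost surely has a basis of exponentially decaying eigenfunctions \cite{GMP,KS}. Every solution is then almost periodic and satisfies
\begin{equation}\label{AL}
\lim_{N\to\infty}\ \sup_{t\in\R}\ \sum_{|j|>N}|q_j(t)|^2=0 .
\end{equation}

Wang and Zhang \cite{WZ} adopted \eqref{AL} as the meaning of Anderson localization for the nonlinear equation. For small $\eps=\eps_1+\eps_2$ they showed that, with high probability, a tail of mass $\delta$ stays below $2\delta$ behind a barrier up to times of order $\delta\eps^{-A}$. Cong, Shi and Zhang \cite{CSZ} extended the time to $\delta\exp(c\log^2\eps/\log|\log\eps|)$. Two points were left open in \cite{WZ}. One is the validity of \eqref{AL} itself, for infinite time. The other is the smallness of $\eps_1$, which the linear theory does not need. We remove the second restriction, and we prove \eqref{AL} for every prescribed datum that decays slightly faster than all powers.

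Put $\jb j=2+|j|$. Call $h:\Z\to[1,\infty)$ \emph{admissible} if $h(j+1)-h(j)\to0$ as $|j|\to\infty$ and
\[
h(j)\ge c\log^\beta\jb j\qquad\text{for some }c>0,\ \beta>1 .
\]
Examples are $1+\frac12\log^\beta\jb j$, and $\jb j^\theta$ with $0<\theta<1$.

\begin{thm}\label{T1}
Let $\eps_1>0$ and $\kappa>0$, and let $h$ be admissible. There exist $\eps_*>0$ and $C$ with the following property. Let $|\eps_2|\le\eps_*$, and fix any initial datum with $|q_j(0)|\le e^{-2h(j)}$ for all $j$. Then, with probability at least $1-\kappa$, the solution of \eqref{nls} is an almost periodic function of $t$ with values in $\ell^2$, and
\begin{equation}\label{main}
\sup_{t\in\R}|q_j(t)|\le Ce^{-h(j)}\qquad\text{for all }j\in\Z .
\end{equation}
\end{thm}

\begin{thm}\label{T2}
Let $\eps_1>0$. There is $c>0$ such that the following holds if $\eps=|\eps_2|>0$ is small enough. Let $j_0\in\mathbb N$ and $N=\lceil\log^2\eps\rceil$. With probability at least $1-\eps^{1/60}$, every solution with $\|q(0)\|_{\ell^2}\le1$ satisfies, for all $t$,
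\[
\sum_{|j|>j_0+N}|q_j(t)|^2\le\sum_{|j|>j_0}|q_j(0)|^2+|t|\exp\Big(-\frac{c\log^2\eps}{\log|\log\eps|}\Big).
\]
\end{thm}

Multiplying $q$ by a constant only rescales $\eps_2$. So Theorem \ref{T1} applies to every datum that is $O(e^{-\log^\beta\jb j})$ for some $\beta>1$, in particular to every finitely supported one. For such a datum, \eqref{AL} holds and all moments $\sum|j|^{s}|q_j(t)|^2$ are bounded for all time, with probability tending to $1$ as $\eps_2\to0$. This establishes, for these data, the picture proposed on empirical grounds by Johansson, Kopidakis and Aubry \cite{JKA}. Theorem \ref{T2} gives the time scale of \cite{CSZ}, for all $\ell^2$ data, at arbitrary disorder. In both theorems the constants are uniform as $\eps_1\to0$, so the regime of \cite{WZ} is included.

The earlier localization results for infinite time construct particular solutions. Invariant tori of full dimension were obtained in \cite{FSW,P} for models without linear hopping, with very rapidly decaying amplitudes. Quasi-periodic solutions of \eqref{nls} were obtained by Bourgain and Wang \cite{BW2} for small $\eps_1$, and by Liu and Wang \cite{LW} at arbitrary disorder. Their initial values depend on $V$, whereas in Theorem \ref{T1} the datum is chosen first. Power law bounds on the second moment are the subject of \cite{BW1,CS}. For related chains, see \cite{DHP} for polynomially long times in equilibrium at arbitrary disorder, and \cite{DGHH} for a lower bound on the maximum of a wave packet.

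We now describe the proofs. In the eigenfunction basis the small divisors are integer combinations $\sum k_i\lambda_i$ of eigenvalues, and their gradient in $V$ is $\sum k_i\phi_i^2$. One therefore needs the squares of arbitrarily many eigenfunctions to be linearly independent, quantitatively. This problem arises in \cite{FKS,K,LW}, and it is why \cite{WZ} avoids the eigenfunction basis. Our main new observation is that it amounts to the invertibility of a symmetric two-particle operator which is \emph{monotone under a tilt of the potential} (Section 4).

The nonlinear part is a KAM iteration. It uses Bourgain's splitting of the Hamiltonian by order of vanishing on a torus \cite{B}; see also \cite{BMP}, and \cite{C} for logarithmic weights. We move the torus at each step so that it always passes through the given datum. The proof of Theorem \ref{T2} combines Section 4 with the barrier method of \cite{BW1,WZ}.

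We do not know whether Theorem \ref{T1} holds for data with power decay, or for all of $\ell^2$. Our small divisor losses cease to be summable at $\beta=1$. The exceptional set of potentials depends on the datum, and we make no claim about the dynamics on it.

\section{Structure of the Hamiltonian in the eigenfunction basis}

For finite $\Lambda\subset\Z$, let $H_\Lambda$ be the restriction of $H$, with eigenvalues $\lambda_i$ and real orthonormal eigenfunctions $\phi_i$. The \emph{center} $x_i$ is the leftmost point where $|\phi_i|$ is maximal. We use three known facts.

\begin{itemize}
\item[(F1)] (\cite{KS}, \cite[Ch.~12]{AW}.) There are $C,\gamma>0$ such that, for every finite interval $\Lambda$,
$\mathbb E\sum_i|\phi_i(x)\phi_i(y)|\le Ce^{-3\gamma|x-y|}$.
\item[(F2)] (\cite{M}, \cite[Ch.~17]{AW}.) For every finite $\Lambda$, the probability that two eigenvalues of $H_\Lambda$, counted with multiplicity, are within $\eta$ of each other is at most $C\eta|\Lambda|^2$.
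\item[(F3)] (Boole's identity and polarization, \cite[Ch.~8]{AW}.) For a real symmetric matrix $A$ and vectors $a,b$ of norm at most $1$, the set $\{s\in\R:|(a,(A+s)^{-1}b)|>t\}$ has measure at most $C/t$, with $C$ absolute.
\end{itemize}
Our constants depend on $\eps_1$ only through an upper bound for it and the constants in (F1). The latter are uniform for small $\eps_1$ \cite{A}.

Theorem \ref{T1} is first proved on $[-L,L]$. In Sections 2--6, the constants $C,c$ may depend on $\eps_1,\kappa,h$, but not on $L$, $\eps_2$, $V$ or the datum. The first bound in the next lemma is the semi-uniform localization of \cite{DJLS}.

\begin{lem}\label{sule}
Let $\Lambda=[-L,L]$ or $[-L,L]\setminus\{0\}$. With probability at least $1-\kappa/10$,
\begin{align}
|\phi_i(x)|&\le C\jb{x_i}e^{-\gamma|x-x_i|},\label{loc}\\
|\lambda_i-\lambda_j|&\ge c\max(\jb{x_i},\jb{x_j})^{-3}\qquad(i\ne j).\label{gap}
\end{align}
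\end{lem}

\begin{proof}
Apply (F1) to each component of $\Lambda$. By Markov's inequality, outside a set of probability $\kappa/20$ we have $\sum_i|\phi_i(x)\phi_i(y)|\le C\jb y^2e^{-2\gamma|x-y|}$ for all $x,y$. Taking $y=x_i$ gives \eqref{loc}.

By (F2), outside another such set, the eigenvalues of $H_{\Lambda\cap[-r,r]}$ are $cr^{-3}$-separated for every dyadic $r$. Take the least dyadic $r\ge\max(r_0,2\jb{x_i},2\jb{x_j})$. The restrictions of $\phi_i,\phi_j$ to $[-r,r]$ are orthonormal eigenfunctions up to errors $O(re^{-\gamma r/2})$. For large $r_0$ this forces $|\lambda_i-\lambda_j|\ge cr^{-3}/10$.
\end{proof}

An eigenfunction centered in an interval $I\subset[-r,r]$, $r\ge2$, has half of its mass within $C\log r$ of $I$. Since $\sum_i\phi_i(x)^2=1$,
\begin{equation}\label{count}
\#\{i:x_i\in I\}\le C(|I|+\log r).
\end{equation}
In particular $\sum_i\jb{x_i}^{-2}\le C$. Also, for every real $r$, \eqref{loc} implies
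\begin{equation}\label{poly}
|\phi_i(x)|\le C_r\jb{x_i}\big(\jb x/\jb{x_i}\big)^r .
\end{equation}
We shall use freely that, for all $\eta,r>0$,
\[
|h(x)-h(y)|\le C_\eta+\eta|x-y|,\qquad \jb x^r\le C_{r,\eta}e^{\eta h(x)} .
\]

Let $\Lambda=[-L,L]$, $h_i=h(x_i)$ and $w_i=e^{-3h_i/2}$. Write $q=C_0\sum z_i\phi_i$. By \eqref{loc}, we can fix $C_0$ so that the restriction of $q(0)$ to $\Lambda$ has coordinates $a_i$ with $|a_i|\le w_i/8$. The equation on $\Lambda$ becomes $\ii\dot z=\partial\cH/\partial\bar z$, where
\begin{equation}\label{ham}
\cH=\lambda\cdot Y+P,\qquad Y_i=|z_i|^2,\qquad P=\frac{\eps_2C_0^2}2\sum_x\Big|\sum_i\phi_i(x)z_i\Big|^4 .
\end{equation}
The Poisson bracket is $\{G,F\}=-\ii\sum_i(\partial_{z_i}G\,\partial_{\bar z_i}F-\partial_{\bar z_i}G\,\partial_{z_i}F)$.

To a monomial $m=\prod z_i^{n_i}\bar z_i^{n_i'}$ we attach its degree $|m|$ and the quantities
\[
\sigma(m)=\sum_i(n_i+n_i')h_i,\quad \mu(m)=\max_{i\in\operatorname{supp}m}h_i,\quad
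\Delta(m)=\operatorname{diam}\{x_i:i\in\operatorname{supp}m\}.
\]
All of them are $0$ for $m=1$. Let $\gamma_0=\gamma/20$. For $G=\sum G_m\,m$ and $1\le s\le5/4$, put
\begin{equation}\label{norm}
\|G\|_s=\sum_m|G_m|W_s(m),\qquad W_s(m)=e^{-s\sigma(m)+3\mu(m)+(2-s)\gamma_0\Delta(m)} .
\end{equation}
Because $P$ is quartic, \eqref{loc} and \eqref{count} give
\begin{equation}\label{P}
\|P\|_1\le C|\eps_2|\sum_xe^{-h(x)}\Big(\sum_i|\phi_i(x)|e^{2\gamma_0|x-x_i|}\Big)^4\le C|\eps_2| .
\end{equation}

\begin{lem}\label{lie}
For $1\le s<s+2\eta\le5/4$ and $n\ge1$,
\begin{equation}\label{Lie}
\frac1{n!}\big\|\{\cdots\{G,F^{(1)}\},\dots,F^{(n)}\}\big\|_{s+2\eta}\le\eta^{-2n}\|G\|_s\prod_{l=1}^n\|F^{(l)}\|_s .
\end{equation}
On the polydisc $\DD_{1/2}$, where $\DD_\rho=\{z:|z_i|\le\rho w_i\text{ for all }i\}$,
\begin{equation}\label{vf}
|\partial F/\partial\bar z_i|\le w_i\|F\|_s .
\end{equation}
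\end{lem}

\begin{proof}
The coefficients of $\{m,m'\}$ have total modulus at most $|m||m'|$. Each of its monomials $m''$ comes from an index $j$ common to $m$ and $m'$, and
\begin{gather*}
\sigma(m'')=\sigma(m)+\sigma(m')-2h_j,\qquad \Delta(m'')\le\Delta(m)+\Delta(m'),\\
\mu(m'')\le\max(\mu(m),\mu(m')).
\end{gather*}
Since $2sh_j\le3\min(\mu(m),\mu(m'))$, we get $W_s(m'')\le W_s(m)W_s(m')$. Moreover $|m|W_{s+\eta}(m)\le W_s(m)/(e\eta)$. Hence
\[
\|\{G,F\}\|_s\le\frac{\|G\|_{s_1}\|F\|_{s_2}}{e^2(s-s_1)(s-s_2)}\qquad(s_1,s_2<s).
\]
Going from $s+\eta$ to $s+2\eta$ in $n$ equal steps gives \eqref{Lie}. If $m$ contains $\bar z_i$, then on $\DD_{1/2}$
\[
|\partial m/\partial\bar z_i|\le|m|2^{1-|m|}e^{-s\sigma(m)+sh_i}\le e^{(s-3)h_i}W_s(m).
\]
This gives \eqref{vf}.
\end{proof}

\section{Construction and estimates of the symplectic transformations}

This section is deterministic. It uses only that the centers satisfy \eqref{count}.

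\subsection*{Small divisors}
For an integer vector $k$, let $\zeta_k=\prod z_i^{(k_i)_+}\bar z_i^{(k_i)_-}$, and write $\sigma(k),\Delta(k)$ for $\sigma(\zeta_k),\Delta(\zeta_k)$. For $k\ne0$, let $\ell=\#\operatorname{supp}k$ and $J=\max_{k_i\ne0}\jb{x_i}$, and define
\[
\Theta(k)=J\,\big(2+\Delta(k)/\ell\big)^{\ell}\prod_{k_i\neq0}|k_i|\ \ge4 .
\]
Note that $\sum|k_i|\jb{x_i}^r\le\Theta(k)^r$ for $r\ge1$. Let
\[
\eta_\nu=\eta_0(\nu+1)^{-(1+\beta)/2},\qquad s_0=1,\qquad s_{\nu+1}=s_\nu+3\eta_\nu ,
\]
with $\eta_0$ chosen so that $s_\nu\to5/4$.

\begin{lem}\label{theta}
\textup{(i)} For $t\ge4$, at most $t^C$ vectors satisfy $\Theta(k)\le t$.

\textup{(ii)} For each $b>0$ and all $k\ne0$,
\[
\Theta(k)^be^{-\eta_\nu(\sigma(k)+\gamma_0\Delta(k))}\le\exp(C_b(1.1)^\nu).
\]

\textup{(iii)} If each center $x_i$ is moved by at most $C\log\jb{x_i}$, then the new value of $\Theta(k)$ is at most $\Theta(k)^{C'}$.
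\end{lem}

\begin{proof}
(i) There are at most $t^C$ choices for $\ell$, $\Delta$ and the leftmost center. Given these, \eqref{count} bounds the number of supports by
\[
\big(C(\Delta+\log t)/\ell\big)^\ell\le C^\ell(2+\Delta/\ell)^\ell\,t\le t^{C}.
\]
The number of $\ell$-tuples of nonzero integers with $\prod|k_i|\le t$ is at most $t^2(\sum_{n\ne0}n^{-2})^\ell\le t^4$.

(ii) Write $\eta=\eta_\nu$. We have
\[
J^be^{-\eta\sigma(k)/2}\le\exp(C\eta^{-1/(\beta-1)}),\qquad (2+\Delta/\ell)^{b\ell}\le(C/\eta)^{b\ell}e^{\eta\gamma_0\Delta}.
\]
It remains to bound the product over $\operatorname{supp}k$ of the factors $(C|k_i|/\eta)^be^{-\eta|k_i|h_i/2}$. Such a factor is at most $1$ if $\eta h_i\ge C\log(1/\eta)$, and it is always at most $(C/\eta^2)^b$. By \eqref{count}, the number of indices with $\eta h_i<C\log(1/\eta)$ is at most $C\exp\big(C(\eta^{-1}\log\eta^{-1})^{1/\beta}\big)$. This is $e^{o(\nu)}$, because $(1+\beta)/(2\beta)<1$.

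(iii) $J$ is multiplied by at most $C$, and $\Delta$ grows by at most $C\log J$. Use $(1+C\ell^{-1}\log J)^\ell\le J^C$.
\end{proof}

\subsection*{Expansion around a torus}
Every series can be written uniquely as $G=\sum_kg_k(Y)\zeta_k$. Given $I=(I_i)$, put
\[
\Pi_0G=\sum_kg_k(I)\zeta_k,\qquad \Pi_1G=\sum_{k,i}\partial_ig_k(I)(Y_i-I_i)\zeta_k,
\]
and $\Pi_2=1-\Pi_0-\Pi_1$.

\begin{lem}\label{proj}
Let $|I_i|\le w_i^2/4$. In each of the norms \eqref{norm}, $\|\Pi_0G\|\le\|G\|$ and $\|\Pi_1G\|\le2\|G\|$. If $|\tilde I_i-I_i|\le\theta w_i^2$ with $\theta\le1/4$, then the projections at $\tilde I$ satisfy
\[
\|\tilde\Pi_0G\|\le\|\Pi_0G\|+\theta\|\Pi_1G\|+C\theta^2\|G\|,\qquad
\|\tilde\Pi_1G\|\le\|\Pi_1G\|+C\theta\|G\| .
\]
\end{lem}

\begin{proof}
Replacing a factor $Y_i$ of a monomial by a number of modulus at most $tw_i^2$ multiplies its norm by at most $t$. Indeed $w_i^2\le e^{-2sh_i}$, and $\mu,\Delta$ do not increase. For a monomial $Y^n\zeta_k$, the two projections therefore multiply the norm by at most $4^{-|n|}$ and $\frac54|n|4^{1-|n|}$.

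Now expand in powers of $\tilde I-I$. In $\tilde\Pi_0(Y^n\zeta_k)$, the terms of order at least two have relative size at most $16\theta^22^{-|n|}$. The terms of order one in $\tilde\Pi_0G$ come from the terms $\partial_ig_k(I)Y_i\zeta_k$ of $\Pi_1G$ on replacing $Y_i$ by $\tilde I_i-I_i$. Finally, $(\tilde\Pi_1-\Pi_1)(Y^n\zeta_k)$ has relative size at most $C\theta|n|2^{-|n|}$.
\end{proof}

Let $\cI^1=\ker\Pi_0$ and $\cI^2=\ker(\Pi_0+\Pi_1)$. For polynomials, these are the ideal generated by the $Y_i-I_i$ and its square. The operator $\{Y_i,\cdot\}$ multiplies $g(Y)\zeta_k$ by $\ii k_i$. So the Leibniz rule gives
\begin{equation}\label{ideal}
\{\cI^1,\cI^1\}\subset\cI^1,\qquad\{\cI^2,\cI^1\}\subset\cI^2,\qquad\{\cI^2,G\}\subset\cI^1\ \text{ for all }G .
\end{equation}
These inclusions extend to series by density and Lemmas \ref{lie} and \ref{proj}.

\subsection*{The iteration}
It acts on triples $(\omega,R,a)$, which consist of a real Hamiltonian $\omega\cdot Y+R$ and a marked point $a$. Take $I_i=|a_i|^2$ and $R_l=\Pi_lR$. Let $Z_1$ be the part of $R_1$ with $k=0$. For $l=0,1$, obtain $F_l$ from $R_l$ by deleting the part with $k=0$ and multiplying the part with index $k\neq0$ by $\ii/(k\cdot\omega)$. Then $F=F_0+F_1$ is real, $F_1\in\cI^1$, and
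\[
\{\omega\cdot Y,F\}=Z_1-R_0-R_1+\text{const}.
\]
Let $\Phi$ be the time one map of $F$, and write $\operatorname{ad}G=\{G,F\}$. The Lie series gives $(\omega\cdot Y+R)\circ\Phi=\omega^+\cdot Y+R^++\text{const}$, where
\begin{gather}
\omega^+\cdot Y=\omega\cdot Y+Z_1+\text{const},\nonumber\\
R^+=R_2+\sum_{n\ge1}\frac1{n!}\operatorname{ad}^n\Big(R_2+\frac{n(R_0+R_1)+Z_1}{n+1}\Big).\label{Rplus}
\end{gather}
The new marked point is $a^+=\Phi^{-1}(a)$.

Starting from $(\lambda,P,a)$, we obtain triples $(\omega^\nu,R^\nu,a^\nu)$. Let $\Phi^\nu$ be the composition of the first $\nu$ maps, so that $\Phi^\nu(a^\nu)=a$. These objects do not depend on the centers, which enter only the estimates. Step $\nu$ requires the non-resonance condition
\begin{equation}\tag{$\mathrm N_\nu$}
|k\cdot\omega^\nu|\ge\alpha2^{-\nu}\Theta(k)^{-b}\qquad\text{for all integer vectors }k\ne0 .
\end{equation}

To control the dependence on the data, we run the iteration for two triples at once. Fix $d>0$. We regard the two values $f,f'$ of a scalar as one element of the algebra $\mathbb C^2$, with the submultiplicative norm
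\[
|f|_d=\max(|f|,|f'|)+|f-f'|/d .
\]
We use this norm for the coefficients in \eqref{norm}, and in the bounds on $z$ and $I$. Lemmas \ref{lie} and \ref{proj} remain true, since their proofs use only the triangle inequality and submultiplicativity. A single triple is treated as a pair of equal triples.

\begin{prop}\label{kam}
Given $\alpha,b>0$ and $r\ge1$, the following holds for small enough $\ve$. Suppose that a pair of triples satisfies
\[
\|P\|_1\le\ve,\qquad|a_i|_d\le w_i/4,\qquad|\lambda_i-\lambda_i'|\le d\jb{x_i}^r,
\]
and that $(\mathrm N_0),\dots,(\mathrm N_{\nu-1})$ hold for both. Then $\nu$ steps are defined. With $\ve_\nu=\ve^{(3/2)^\nu}$,
\begin{gather}
\|R_0^\nu\|_{s_\nu}\le\ve_\nu,\qquad\|R_1^\nu\|_{s_\nu}\le\ve_\nu^{3/5},\qquad\|R^\nu\|_{s_\nu}\le1,\label{k1}\\
|\omega_i^\nu-\lambda_i|_d\le\ve^{1/2}e^{-h_i/2},\qquad|a_i^\nu-a_i|_d\le\ve^{1/2}w_i,\label{k2}\\
\Phi^\nu(\DD_{1/3})\subset\DD_{1/2},\qquad\|G\circ\Phi^\nu\|_{s_\nu}\le2\|G\|_1\ \text{ for all }G.\label{k3}
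\end{gather}
\end{prop}

\begin{proof}
The case $\nu=0$ follows from Lemma \ref{proj}. We carry out step $\nu$ and drop the superscript. Let $\Gamma$ denote any quantity bounded by $\exp(C(1.1)^\nu)$, where $C$ may depend on $\alpha,b,r$. For small $\ve$, we have $\Gamma\le\ve_\nu^{-1/100}$.

By \eqref{k2}, $|k\cdot(\omega-\omega')|\le2d\,\Theta(k)^r$. So $(\mathrm N_\nu)$ gives $|1/(k\cdot\omega)|_d\le C4^\nu\Theta(k)^{2b+r}$, and Lemma \ref{theta}(ii) yields
\[
\|F_0\|_{s_\nu+\eta_\nu}\le\Gamma\ve_\nu,\qquad\|F_1\|_{s_\nu+\eta_\nu}\le\Gamma\ve_\nu^{3/5}.
\]
By \eqref{vf}, during unit time the flow of $F$ moves $z_i$ by at most $\Gamma\ve_\nu^{3/5}w_i$, as long as it stays in $\DD_{1/2}$. By \eqref{Lie} the Lie series converge, and
\[
\|G\circ\Phi\|_{s_{\nu+1}}\le(1+\Gamma\ve_\nu^{3/5})\|G\|_{s_\nu},\qquad
\|R^+\|_{s_{\nu+1}}\le\|R\|_{s_\nu}+\Gamma\ve_\nu^{3/5}.
\]
Since $W_s(Y_i)\ge e^{h_i/2}$, we also have $|\omega_i^+-\omega_i|_d\le\ve_\nu^{3/5}e^{-h_i/2}$. Summing these increments over the steps gives \eqref{k2}, \eqref{k3} and the last bound in \eqref{k1} at step $\nu+1$.

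Next, expand \eqref{Rplus} into iterated brackets of one of $R_0,R_1,Z_1,R_2$ with $F_0$'s and $F_1$'s. We first project at the old $I$, using \eqref{ideal}.

The terms made of $R_2$ and $F_1$'s alone lie in $\cI^2$. Every other term contains $R_0$ or $F_0$, or else two factors of size $\Gamma\ve_\nu^{3/5}$.

The terms containing neither $R_0$ nor $F_0$ lie in $\cI^1$, and so does $\{R_2,F_0\}$. Every other term contains $R_0$ or $F_0$ together with one more factor of size at most $\Gamma\ve_\nu^{3/5}$. Hence, by \eqref{Lie},
\begin{equation}\label{old}
\|\Pi_1R^+\|_{s_{\nu+1}}\le\Gamma\ve_\nu,\qquad\|\Pi_0R^+\|_{s_{\nu+1}}\le\Gamma\ve_\nu^{8/5}.
\end{equation}

It remains to move the torus. Let $\theta$ be the maximum of $|Y_j-I_j|_d/w_j^2$, over all $j$ and along the trajectory from $a$ to $a^+$. The bracket $\{Y_i,F\}$ involves only terms with $k_i\ne0$, and for these $e^{3\mu}\ge w_i^{-2}$. The function $F_1$ is a combination of the $(Y_j-I_j)\zeta_k$, with the same coefficients as its monomials $Y_j\zeta_k$. Estimating as in \eqref{vf}, we find along the trajectory
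\[
|\{Y_i,F\}|_d\le w_i^2\big(\|F_0\|+\theta\|F_1\|\big).
\]
Thus $\theta\le2\|F_0\|\le\Gamma\ve_\nu$. By Lemma \ref{proj}, \eqref{old} persists for the projections at $I_i^+=|a_i^+|^2$. Since $\Gamma\ve_\nu\le\ve_{\nu+1}^{3/5}$ and $\Gamma\ve_\nu^{8/5}\le\ve_{\nu+1}$, the induction is complete.
\end{proof}

\section{Transversality of the eigenvalues}

For a real vector $k$, put
\[
g_y(k)=\sum_ik_i\phi_i(y)^2=\frac{\partial(k\cdot\lambda)}{\partial v_y}.
\]
This is the diagonal of the matrix $M=\sum k_i\phi_i\phi_i^{T}$, which commutes with $H_\Lambda$. We want to recover $M$ from its diagonal.

Let $\Omega=\{(x,y)\in\Lambda^2:x<y\}$. Define a real \emph{symmetric} operator $T=T_\Lambda$ on $\ell^2(\Omega)$ by
\begin{multline*}
(Tf)(x,y)=(v_x-v_y)f(x,y)\\
+\eps_1\big(f(x-1,y)+f(x+1,y)-f(x,y-1)-f(x,y+1)\big),
\end{multline*}
where $f=0$ outside $\Omega$. If $M$ is any symmetric matrix with upper triangle $f$ and diagonal $g$, then
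\begin{equation}\label{comm}
[H_\Lambda,M]_{xy}=(Tf)(x,y)+\eps_1(g_y-g_x)\mathbf 1_{y=x+1}\qquad(x<y).
\end{equation}
So it suffices to invert $T$. Its principal minors are nonzero polynomials in $V$, as one sees by taking $v_x=tx$ with $t$ large. They are therefore almost surely nonzero.

\begin{lem}\label{half}
Let $\Lambda=[1,L]$, let $u=(x,y)$ and $u'=(x',y')$ belong to $\Omega$, and let $r=\max(y,y')$. Then $\PP(|T^{-1}(u,u')|>t)\le Crt^{-1/2}$.
\end{lem}

\begin{proof}
Let $\chi(j)=\max(r-j,0)$. Replacing $V$ by $V+s\chi$ replaces $T$ by $T+sU$, where $U$ is multiplication by $\chi(x)-\chi(y)$. This function is at least $1$ on $\Omega'=\{(x,y)\in\Omega:x<r\}$ and vanishes elsewhere. Both $u$ and $u'$ lie in $\Omega'$.

By the Schur complement formula, the block of $(T+sU)^{-1}$ on $\Omega'$ equals $U^{-1/2}(A+s)^{-1}U^{-1/2}$, where $A$ is symmetric and independent of $s$. By (F3), the set of $s$ for which the $(u,u')$ entry exceeds $t$ in modulus has measure at most $C/t$.

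The laws of $V$ and $V+s\chi$ differ by at most $|s|r^2$ in total variation. Averaging over $0\le s\le s_*$ bounds our probability by $s_*r^2+C/(s_*t)$. Take $s_*=1/(r\sqrt t)$.
\end{proof}

On $[-L,L]$, a monotone tilt must shift a whole half of the box, and its cost grows with $L$. To obtain a bound uniform in $L$, we treat the two halves separately and join them by averaging over $v_0$.

\begin{prop}\label{trans}
Let $\Lambda=[-L,L]$. There is an absolute constant $p\geq1$ such that, with probability at least $1-2\kappa/5$,
\begin{equation}\label{ND}
|k_i|\le C\jb{x_i}^p\sum_y\jb y^p|g_y(k)|\qquad\text{for all real }k\text{ and all }i .
\end{equation}
\end{prop}

\begin{proof}
Within the proof, $p$ may increase from line to line. Write $\jb u=\max(\jb x,\jb y)$ for $u=(x,y)$. It is enough to prove
\begin{equation}\label{Tinv}
|T^{-1}(u,u')|\le C\jb u^p\jb{u'}^p\qquad\text{for all }u,u'\in\Omega .
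\end{equation}
Indeed, \eqref{comm} then gives $|M_{xx'}|\le C\jb x^p\jb{x'}^p\sum_y\jb y^p|g_y|$. Now use $k_i=(\phi_i,M\phi_i)$ and \eqref{poly}.

\medskip\noindent\textbf{Step 1: removing the origin.}
Let $\Lambda^\circ=\Lambda\setminus\{0\}$ and $T^\circ=T_{\Lambda^\circ}$. This operator is a direct sum over the three sets
\[
\Omega_-=\{x<y<0\},\qquad\Omega_0=\{x<0<y\},\qquad\Omega_+=\{0<x<y\}.
\]
Let $(\lambda^\circ_i,\psi_i)$ be the eigenpairs of $H_{\Lambda^\circ}$, with centers $x_i^\circ$. We work on the event of Lemma \ref{sule} for $\Lambda^\circ$. Each $\psi_i$ then lives on one side of the origin. On $\Omega_0$, the eigenvalues of $T^\circ$ are differences $\lambda_i^\circ-\lambda_j^\circ\ne0$.

Write $G^\circ=(T^\circ)^{-1}$. We claim that, after excluding a further set of probability $\kappa/10$,
\begin{align}
|G^\circ(u,u')|&\le C\jb u^p\jb{u'}^p,\label{G1}\\
|G^\circ(u,u')|&\le C\jb u^{-6}\jb{u'}^p\quad\text{if $u$ has a coordinate equal to }\pm1,\label{G2}\\
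|G^\circ((x,1),(-1,y))|&\le C\jb x^{-6}\jb y^{-6}\quad\text{for }x<0<y.\label{G3}
\end{align}
On $\Omega_\pm$, \eqref{G1} follows from Lemma \ref{half}, its mirror image, and a union bound.

For the rest, fix $u'=(x',y')$. Let $M$ be the symmetric matrix with zero diagonal and upper triangle $G^\circ(\cdot,u')$, and put $\hat M_{ij}=(\psi_i,M\psi_j)$. By \eqref{comm},
\begin{equation}\label{Mhat}
(\lambda_i^\circ-\lambda_j^\circ)\hat M_{ij}=\psi_i(x')\psi_j(y')-\psi_i(y')\psi_j(x').
\end{equation}
By \eqref{gap} and \eqref{poly}, the terms with $i\ne j$ in $M_{xy}=\sum\psi_i(x)\hat M_{ij}\psi_j(y)$ contribute at most $C\jb{u'}^p\jb x^{-6}\jb y^{-6}$.

If $u'\in\Omega_0$, then all $\hat M_{ii}$ vanish, and \eqref{G1} and \eqref{G2} follow. If $u'\in\Omega_\pm$, then $|\hat M_{ii}|\le C\jb{x_i^\circ}^p\jb{u'}^p$ by \eqref{G1}. Hence
\[
\sum_i|\hat M_{ii}\psi_i(\pm1)\psi_i(y)|\le C\jb{u'}^p\jb y^{-6},
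\]
which gives \eqref{G2}. Finally, \eqref{Mhat} shows that
\[
G^\circ((x,1),(-1,y))=\sum_{x_i^\circ<0<x_j^\circ}\frac{\psi_i(x)\psi_i(-1)\psi_j(1)\psi_j(y)}{\lambda_i^\circ-\lambda_j^\circ}.
\]
So \eqref{G3} follows from \eqref{gap} and \eqref{poly}.

\medskip\noindent\textbf{Step 2: the Schur complement.}
Fix $V|_{\Lambda^\circ}$ as in Step 1. The remaining points of $\Omega$ form the set $\Sigma=\{(x,0):x<0\}\cup\{(0,y):y>0\}$, which we identify with $\Lambda^\circ$. Its two parts are not adjacent. Let $E$ be the block of $T$ that couples $\Sigma$ to its complement. It has entries $\pm\eps_1$ and reaches only points with a coordinate $\pm1$. With $S=T|_\Sigma-E^TG^\circ E$ and $\Psi=(-E^TG^\circ,\,1)$,
\[
T^{-1}=(G^\circ\oplus0)+\Psi^TS^{-1}\Psi .
\]
By \eqref{G2}, $|\Psi(x,u)|\le C\jb x^{-6}\jb u^p$. Hence \eqref{Tinv} will follow from
\begin{equation}\label{Sinv}
|S^{-1}(x,y)|\le C\jb x^4\jb y^4 .
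\end{equation}

The variable $v_0$ enters $S$ only through the diagonal term $v_0\operatorname{sgn}(x)$. Therefore
\[
\operatorname{sgn}\cdot S=v_0+A+K,
\]
where $A$ and $K$ do not depend on $v_0$. Here $A$ is block diagonal with respect to the two parts of $\Sigma$, and hence symmetric. The matrix $K$ couples the two parts, and it does so only through $\Omega_0$. So \eqref{G3} gives $|K(x,y)|\le C\jb x^{-6}\jb y^{-6}$. Thus $K=D\tilde KD$, with $D=\operatorname{diag}(\jb x^{-4})$ and $\|\tilde K\|\le C$.

\medskip\noindent\textbf{Step 3: averaging over $v_0$.}
Put
\[
X(v)=D(A+v)^{-1}D,\quad\Xi(v)=\sum_{x,y}|X_{xy}(v)|^{1/2},\quad f(v)=\det(1+X(v)\tilde K).
\]
The resolvent identity gives
\begin{equation}\label{res}
D(v+A+K)^{-1}D=(1+X\tilde K)^{-1}X .
\end{equation}
By (F3), $\int\Xi\,d\varpi\le C$ for every probability measure $\varpi$ on $\R$ with density at most $1$. By Hadamard's inequality, $|f|$ and all cofactors of $1+X\tilde K$ are bounded by
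\[
\prod_x\Big(1+C\sum_y|X_{xy}|\Big)\le e^{C\Xi}.
\]

At $v=\ii t$, the trace norm of $X\tilde K$ is at most $C/t$. So $|f(\ii t_0)|\ge1/2$ for a constant $t_0\ge1$. Let $\varpi$ be the Poisson measure at $\ii t_0$. The function $f(v)=\det(v+A+K)/\det(v+A)$ is rational with real poles, so
\[
\int\log|f|\,d\varpi\ge\log|f(\ii t_0)|\ge-\log2 .
\]
Since $\log^+|f|\le C\Xi$, it follows that $\int\log^-|f|\,d\varpi\le C$. The density of $\varpi$ is bounded below on $[0,1]$. By Markov's inequality, $\Xi(v_0)+\log^-|f(v_0)|\le C$ outside a set of $v_0\in[0,1]$ of measure $\kappa/10$. For such $v_0$, Cramer's rule and \eqref{res} give \eqref{Sinv}.
\end{proof}

Lemma \ref{half} also gives a Wegner estimate for arbitrary integer combinations of eigenvalues. We will use it for Theorem \ref{T2}.

\begin{lem}\label{wegner}
Let $\Lambda=[1,N]$, and label the eigenvalues in increasing order. For every integer vector $k\ne0$ and $0<\eta\le1$,
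\[
\PP(|k\cdot\lambda|\le\eta)\le CN^5|k|_1\,\eta^{1/7}.
\]
\end{lem}

\begin{proof}
Let $t\ge1$. By Lemma \ref{half} and (F2), outside a set of probability $CN^5t^{-1/2}$, all entries of $T^{-1}$ are at most $t$ in modulus and all eigenvalue gaps are at least $1/t$. Call such potentials regular. For them, \eqref{comm} gives
\[
1\le|k|_2=\|M\|_{HS}\le CN^2t\max_y|g_y(k)|.
\]

Fix $y$ and all the variables other than $v_y$. Cut $[0,1]$ into intervals of length $c/(N^2t^2|k|_1)$. Suppose that one of them contains a regular potential at which the maximum above is attained at $y$. On this interval the gaps stay above $1/(2t)$, so $|\partial_{v_y}^2(k\cdot\lambda)|\le4t|k|_1$. Therefore $|\partial_{v_y}(k\cdot\lambda)|\ge c'/(N^2t)$ on the whole interval, and $|k\cdot\lambda|\le\eta$ holds on a subset of measure at most $C\eta N^2t$.

Summing over the intervals and over $y$ gives $CN^5t^3|k|_1\eta$. Take $t=\eta^{-2/7}$.
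\end{proof}

\section{Estimates on measure}

Let $\Lambda=[-L,L]$, and let $\cG$ be the set of $V\in[0,1]^\Lambda$ satisfying \eqref{loc}, \eqref{gap} and \eqref{ND}. Then $\PP(\cG)\ge1-\kappa/2$. For $V\in\cG$, we run the iteration of Section 3 from the triple $(\lambda,P,a)$ of \eqref{ham}, with $\alpha=\kappa/4$. Let $\cG_\nu$ be the set of $V\in\cG$ for which $(\mathrm N_0),\dots,(\mathrm N_{\nu-1})$ hold, where $\Theta=\Theta_V$ is computed from the centers of $V$.

\begin{prop}\label{meas}
There is $b$ such that, for all small enough $|\eps_2|$, and all $L$ and $\nu$,
\[
\PP(\cG_\nu\setminus\cG_{\nu+1})\le\alpha2^{-\nu}.
\]
\end{prop}

The constants $C,c$ in this section do not depend on $b$. Only the threshold for $\eps_2$ does. We first compare the eigenfunctions of two potentials in $\cG$. Nothing is assumed about the potentials between them.

\begin{lem}\label{match}
Let $V$ and $V'=V+\tau\delta_y$ belong to $\cG$, with $|\tau|\le c\jb y^{-4}$. The eigenpairs of $V'$ can be labelled, and their signs chosen, so that $(\phi_i,\phi_i')\ge0.98$ and
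\begin{align}
|x_i'-x_i|&\le C\log\jb{x_i},\label{m1}\\
|\lambda_i'-\lambda_i|&\le2|\tau\phi_i(y)|,\label{m2}\\
|\phi_i'(x)-\phi_i(x)|&\le C|\tau|\jb y^Ce^{-\gamma(|x_i-y|+|x-y|)/4},\label{m3}\\
|\lambda_i'-\lambda_i-\tau\phi_i(y)^2|&\le C\tau^2\jb y^C.\label{m4}
\end{align}
\end{lem}

\begin{proof}
The matrix $O_{ij}=(\phi_i,\phi_j')$ is orthogonal, and
\begin{equation}\label{ov}
(\lambda_j'-\lambda_i)O_{ij}=\tau\phi_i(y)\phi_j'(y).
\end{equation}
Fix $i$. By \eqref{loc} and \eqref{count}, the indices $j$ with $|x_j'-x_i|>C\log\jb{x_i}$ contribute at most $1/100$ to $\sum_jO_{ij}^2=1$. By \eqref{gap}, all but at most one of the other indices satisfy $|\lambda_j'-\lambda_i|\ge c\jb{x_i}^{-3}$. By \eqref{ov} and \eqref{poly}, these contribute at most
\[
C\tau^2\jb{x_i}^6\phi_i(y)^2\le C\tau^2\jb y^8\le1/100.
\]
So one index $j$ has $O_{ij}^2\ge0.98$. By orthogonality this defines a bijection, which we take as the labelling.

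Now \eqref{m1} holds, and \eqref{m2} follows from \eqref{ov}. By \eqref{m1}, $\jb{x_i'}$ is comparable to $\jb{x_i}$, and $|\phi_i'(x)|\le C\jb{x_i}^Ce^{-\gamma|x-x_i|}$. By \eqref{m2} and \eqref{poly}, $|\lambda_i'-\lambda_i|$ is an arbitrarily small multiple of $\jb{x_i}^{-3}$ if the constant in the hypothesis is small.

Let $j\neq i$. Apply \eqref{gap} to $V$ if $|x_i|\ge|x_j|$, and to $V'$ otherwise. In both cases we get $|\lambda_i'-\lambda_j|\ge c\jb{x_i}^{-3}\jb{x_j}^{-3}$. So
\[
|O_{ji}|\le C|\tau|\jb{x_i}^C\jb{x_j}^Ce^{-\gamma(|x_i-y|+|x_j-y|)} .
\]
Also $1-O_{ii}\le\sum_{j\ne i}|O_{ji}|$. Inserting these bounds in
\[
\phi_i'-\phi_i=(O_{ii}-1)\phi_i+\sum_{j\ne i}O_{ji}\phi_j
\]
gives \eqref{m3}. Then \eqref{ov} with $j=i$ gives \eqref{m4}.
\end{proof}

For an integer vector $k\ne0$, let $[k]=\max_i|k_i|\jb{x_i}^{-p}\ge\Theta(k)^{-p}$. By \eqref{ND}, there is a site $y$ with
\begin{equation}\label{site}
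|g_y(k)|\ge c[k]\jb y^{-p-2}.
\end{equation}
We call such a site \emph{transversal} for $(V,k)$. By \eqref{poly}, $|g_y(k)|\le C\Theta(k)^{p+4}\jb y^{-p-3}$. So every transversal site satisfies $\jb y\le\Theta(k)^C$.

\begin{lem}\label{mono}
There is $C_1$ such that, for every $b$, the following holds for small enough $|\eps_2|$. Let $V$ and $V'=V+\tau\delta_y$ belong to $\cG_\nu$. Suppose that $y$ is transversal for $(V,k)$ and that $|\tau|\le\Theta_V(k)^{-C_1}$. Then Lemma \ref{match} applies, and with its labelling
\[
|k\cdot\omega^\nu(V')-k\cdot\omega^\nu(V)|\ge|\tau|\,\Theta_V(k)^{-C_1}.
\]
\end{lem}

\begin{proof}
Lemma \ref{match} applies for large $C_1$, because $\jb y\le\Theta(k)^C$. We use the centers and weights of $V$ for both triples. Put $d=C_2|\tau|\jb y^{-p-2}$, with $C_2$ a large constant. Then $d\le1$ for large $C_1$.

By \eqref{m2} and \eqref{poly}, $|\lambda_i-\lambda_i'|\le d\jb{x_i}^{p+3}$. By \eqref{m3},
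\[
|a_i-a_i'|\le C|\tau|\jb y^Ce^{-h(y)/2}w_i\le dw_i/16 .
\]
The exponential in \eqref{m3} is at most $e^{-\gamma(|x-y|+|x-x_i|)/8}$, and $2\gamma_0<\gamma/8$. So the computation in \eqref{P} gives
\[
\|P-P'\|_1\le C|\eps_2\tau|\jb y^Ce^{-h(y)}\le d|\eps_2| .
\]
By \eqref{m1} and Lemma \ref{theta}(iii), both triples satisfy $(\mathrm N_0),\dots,(\mathrm N_{\nu-1})$ with $\Theta_V$ and the exponent $C'b$.

Thus Proposition \ref{kam} applies to the pair, with $\ve=C|\eps_2|$. By \eqref{k2}, the values of $k\cdot(\omega^\nu-\lambda)$ at $V$ and at $V'$ differ by at most
\[
d\,\ve^{1/2}\sum_i|k_i|e^{-h_i/2}\le C\ve^{1/2}|\tau|[k]\jb y^{-p-2}\le\tfrac14|\tau g_y(k)| .
\]
The last inequality uses \eqref{site} and the smallness of $\eps_2$. By \eqref{m4}, for large $C_1$,
\[
|k\cdot(\lambda'-\lambda)-\tau g_y(k)|\le C\tau^2\jb y^C\Theta(k)\le\tfrac14|\tau g_y(k)| .
\]
Since $|g_y(k)|\ge\Theta(k)^{-C}$, the lemma follows.
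\end{proof}

\begin{proof}[Proof of Proposition \ref{meas}]
For $n\ge2$ and $y\in\Lambda$, let $E_{n,y}$ be the set of $V\in\cG_\nu$ for which some $k$ has these three properties: it violates $(\mathrm N_\nu)$, it satisfies $2^n\le\Theta_V(k)<2^{n+1}$, and $y$ is transversal for $(V,k)$. These sets cover $\cG_\nu\setminus\cG_{\nu+1}$, and $E_{n,y}$ is empty unless $\jb y\le2^{Cn}$.

Fix all the variables other than $v_y$, and restrict $v_y$ to an interval of length $2^{-C_1(n+1)}$. If $E_{n,y}$ meets this segment, choose a point $V^0$ of the intersection. Label the eigenpairs of all its other points by applying Lemma \ref{match} to $V^0$. For any two of these points, eigenfunctions with the same label have overlap larger than $0.9$. So the labelling agrees with the one that Lemma \ref{match} gives for those two points.

By Lemma \ref{theta}(iii) and (i), at most $2^{Cn}$ vectors $k$ occur in this common labelling. By Lemma \ref{mono}, two points with the same $k$ are at distance at most $2\alpha2^{-\nu}2^{-bn}2^{C_1(n+1)}$. Summing over $k$, over the intervals and over $y$, we get
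\[
\PP\Big(\bigcup_yE_{n,y}\Big)\le\alpha2^{-\nu}2^{(C_3-b)n},
\]
where $C_3$ does not depend on $b$. Take $b=C_3+1$ and sum over $n$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

By Proposition \ref{meas}, the event $\cG^L=\bigcap_\nu\cG_\nu$ has probability at least $1-\kappa/2-2\alpha=1-\kappa$. Let $V\in\cG^L$, and let $q^L(t)=C_0\sum z_i(t)\phi_i$ be the solution on $[-L,L]$.

The curve $\xi^\nu(t)=(e^{-\ii\omega_i^\nu t}a_i^\nu)_i$ lies in $\DD_{1/3}$, on the torus $\{Y_i=|a_i^\nu|^2\}$. The differential of $R_2^\nu$ vanishes on this torus. By \eqref{k1} and \eqref{vf}, $\xi^\nu$ therefore solves the equations of $\cH\circ\Phi^\nu$ up to an error $O(\ve_\nu^{3/5})$. For fixed $L$, \eqref{k3} bounds the differential of the symplectic map $\Phi^\nu$ uniformly in $\nu$.

So $\Phi^\nu(\xi^\nu(t))$ starts at $a$, stays in $\DD_{1/2}$, and solves the equations of $\cH$ up to an error that tends to $0$. By Gronwall's inequality, it converges to $z(t)$ for every $t$. Hence $z(t)\in\DD_{1/2}$ for all $t$, and
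\begin{equation}\label{unif}
\sup_t|q_j^L(t)|\le C_0\sum_i|\phi_i(j)|w_i\le Ce^{-h(j)} .
\end{equation}

Next, fix $j$ and apply \eqref{k3} to $G=C_0\sum_i\phi_i(j)z_i$. Its norm $\|G\|_1$ is bounded by a constant $C_j$ independent of $L$. In $G\circ\Phi^\nu(\xi^\nu(t))$, the monomials with $\sigma(m)>K$ contribute at most $2C_je^{-K/4}$. By \eqref{count}, the number of the other monomials is bounded in terms of $K$ alone. Their frequencies are at most $CK$ and their coefficients at most $2C_j$.

Thus, for every $K$, the function $G\circ\Phi^\nu(\xi^\nu(t))$ is uniformly within $2C_je^{-K/4}$ of a trigonometric polynomial whose length, frequencies and coefficients are bounded independently of $\nu$ and $L$. By compactness, this property passes to pointwise limits. In particular it holds for $q_j^L$.

With probability at least $1-\kappa$, the potential belongs to $\cG^L$ for infinitely many $L$. By \eqref{unif} and the equation, a subsequence of the corresponding $q^L$ converges in $\ell^2$, locally uniformly in $t$. The limit solves \eqref{nls} with the given datum, so by uniqueness it is $q(t)$. This proves \eqref{main}. Each $q_j$ is a uniform limit of trigonometric polynomials, and by \eqref{main} so is the $\ell^2$-valued function $q$. \qed

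\section{Proof of Theorem \ref{T2}}

Constants now depend only on $\eps_1$. We treat the right tail, and we translate so that the barrier $[j_0+1,j_0+N]$ becomes $\Lambda=[1,N]$. Let $K=\lfloor c_1|\log\eps|/\log|\log\eps|\rfloor$, with $c_1$ so small that $(2N+1)^{2K+2}\le\eps^{-1/100}$. By Lemma \ref{wegner}, (F1) and Markov's inequality, outside a set of probability $CN\eps^{1/50}$ we have
\begin{equation}\label{bar}
|k\cdot\lambda|\ge\eps^{1/4}\quad(0<|k|_1\le2K+2),\qquad|\phi_i(x)|\le\eps^{-1/100}e^{-\gamma|x-x_i|}.
\end{equation}

Let $\cH=\lambda\cdot Y+P$ be the Hamiltonian \eqref{ham} on $\Lambda$, with $C_0=1$. Put $\rho=\eps^{-1/20}$ and
\[
|G|_s=\sum_m|G_m|(\rho e^{-s})^{|m|}e^{\gamma\Delta(m)},\qquad0\le s\le3 .
\]
The proof of \eqref{Lie} applies to these norms. By \eqref{bar}, $|P|_0\le N^5\eps^{0.76}\le\eps^{3/4}$.

We make $K$ Birkhoff steps, each with $\eta=1/(2K)$ in \eqref{Lie}. At step $n$, a generator $F_n$ removes the monomials of degree $2n+2$ with $k\ne0$. If the nonquadratic part of the Hamiltonian has norm at most $2\eps^{3/4}$, then $F_n$ has norm at most $2\eps^{1/2}$ by \eqref{bar}. The step multiplies the former norm by at most $1+CK^2\eps^{1/2}$, and it creates only terms of higher degree. So the bound $2\eps^{3/4}$ persists. With $\Phi=\Phi_1\circ\dots\circ\Phi_K$, we obtain
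\[
\cH\circ\Phi=\lambda\cdot Y+Z(Y)+R,\qquad|R|_1\le1,
\]
where $R$ contains only monomials of degree at least $2K+4$. Every monomial that occurs has equal degrees in $z$ and $\bar z$. Hence $\Phi$ preserves the $\ell^2$ norm, and it is a diffeomorphism of the unit ball.

Let
\[
Q_0=\sum_{x_i>N/2}|z_i|^2,\qquad Q=Q_0\circ\Phi^{-1}.
\]
On the unit ball,
\begin{equation}\label{Q}
0\le Q\le\sum_{j\in\Lambda}|q_j|^2,\qquad|\{Q,\cH\}|\le\sup|\{Q_0,R\}|\le\eps^{K/20}.
\end{equation}

We next show that $Q-Q_0$ is concentrated near the middle of $\Lambda$. Define $|\cdot|_s^*$ like $|\cdot|_s$, but adjoin the point $N/2$ to the centers when computing $\Delta(m)$. The estimate \eqref{Lie} remains true with the starred norm on $G$ and on the left side. A monomial of $F_n$ contributes to $\{Q_0,F_n\}$ only if it has centers on both sides of $N/2$. So $|\{Q_0,F_n\}|_2^*\le|F_n|_1\le2\eps^{1/2}$. From
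\[
Q-Q_0=\sum_{n=1}^K(Q_0\circ\Phi_n^{-1}-Q_0)\circ\Phi_{n-1}^{-1}\circ\dots\circ\Phi_1^{-1}
\]
we get $|Q-Q_0|_3^*\le CK\eps^{1/2}\le1$. On the unit ball, therefore,
\[
|\partial(Q-Q_0)/\partial\bar z_i|\le e^{-\gamma|x_i-N/2|}.
\]
Since $\partial/\partial\bar q_j=\sum_i\phi_i(j)\,\partial/\partial\bar z_i$, \eqref{bar} gives
\begin{equation}\label{ends}
\Big|\frac{\partial Q}{\partial\bar q_1}\Big|+\Big|\frac{\partial Q}{\partial\bar q_N}-q_N\Big|\le CN\eps^{-1/100}e^{-\gamma N/2}\le e^{-\gamma N/3}.
\end{equation}

Finally, let $\tilde Q=Q+\sum_{j>N}|q_j|^2$. Along any solution of \eqref{nls} of norm at most $1$,
\[
\frac{d\tilde Q}{dt}=\{Q,\cH\}+2\eps_1\operatorname{Im}\Big(\overline{\frac{\partial Q}{\partial\bar q_1}}\,q_0+\overline{\Big(\frac{\partial Q}{\partial\bar q_N}-q_N\Big)}\,q_{N+1}\Big).
\]
By \eqref{Q} and \eqref{ends}, the right side is at most $\exp(-c\log^2\eps/\log|\log\eps|)$ in modulus. Also
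\[
\sum_{j>N}|q_j|^2\le\tilde Q\le\sum_{j\ge1}|q_j|^2 .
\]
Integrating in time gives the required bound for the right tail. The left tail is symmetric, and the total exceptional probability is at most $CN\eps^{1/50}\le\eps^{1/60}$. \qed

\end{document}
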